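\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\Eg}{E_{\mathrm g}}
\newcommand{\Em}{E_{\mathrm m}}
\newcommand{\Es}{E_{\mathrm s}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\ve}{\mathbf{e}}

\title{Smectic order in three-dimensional monomer-tetramer models of Heilmann--Lieb type with contact attraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study hard $2\times2$ plates on $\Z^3$, in all three orientations, at chemical potential $\mu$. Parallel plates attract with strength $a>0$ per side contact and $b\ge0$ per face contact. For $-4(a+b)<\mu<10a+4b$ and low temperatures, we prove that the system is a smectic liquid crystal. There are exactly twelve extremal periodic Gibbs measures. In each of them the plates align, translation symmetry is broken in exactly one direction, and correlations decay exponentially. The layering is entropic, since the energy does not distinguish it from infinitely many other ground states. To our knowledge, this is the first proof of such a phase for hard particles in three dimensions. The fluidity of the layers is proved with the cluster swapping construction that He (2026) devised for dimers with lateral attraction.
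\end{abstract}

\section{Introduction}

Liquid crystals are classified by the translations that survive the alignment of the molecules~\cite{dGP}. In three dimensions, a nematic is translation invariant in all directions, a smectic in two, and a columnar phase in one. In 1979, Heilmann and Lieb~\cite{HL} took up the problem of deriving orientational order without complete translational order from a microscopic model. They introduced five lattice models of hard dimers or flat tetramers with attractive interactions, proved that the particles align at low temperatures, and conjectured that complete translational order is absent.

Two of the three phases have since been obtained. Nematic order is known, in ranges of parameters, for the Heilmann--Lieb dimer models~\cite{Alb,JL,HeI,HeLat}, for long rods in the plane~\cite{IVZ,DG,HeRods}, and for thin plates in space~\cite{DGJ}. Hadas--Peled~\cite{HP} proved columnar order for $2\times2$ hard squares on $\Z^2$, and He~\cite{HeTet} recently established a discotic columnar phase for the Heilmann--Lieb tetramer model with side-to-side attraction. The smectic case in three dimensions has remained open. One can build stripes into the ground states of a Hamiltonian, but the layers formed by hard particles arise from entropy. They are well documented in simulations, both in the continuum~\cite{FLS} and on the lattice~\cite{MRDDR}, and we know of no proof of their existence.

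In this paper, we prove smectic order for tetramers that attract in proportion to their contact, as the dimers do in Models~II and~V of~\cite{HL}. In a ground state, all plates are horizontal (say), and each horizontal \emph{sheet} is an arbitrary tiling by $2\times2$ squares, unrelated to the tilings of the other sheets. Three things must be shown at positive temperature.

First, the plates in each sheet arrange themselves in parallel lanes of width two. Here we follow the stick method of Hadas--Peled~\cite{HP}, with a different counting argument that accommodates the attraction and the third dimension. Second, the lanes of consecutive sheets lie on top of one another, and so form layers. When $b=0$, the sheets interact only through rare upright plates, and we use reflection positivity to turn this weak coupling into exact alignment.

Third, the layers do not crystallize. Two independent samples disagree on about half of each lane, and the attraction connects neighboring lanes. Hence the disagreement components of van den Berg~\cite{vdB} are not confined to lanes. We use instead the main idea of He~\cite{HeLat}, which is a version of Sheffield's cluster swapping~\cite{Sheffield}. When the attraction is bilinear in the occupation numbers, the cost of exchanging two samples on one side of an edge is proportional to the product of their differences at the two endpoints. One may therefore cut every edge on which this product vanishes. In our model, the resulting clusters stay in single lanes and stop at vacancies. The sealed boxes of~\cite{HP,HeLat} and the shifted-grid energy estimate of~\cite{HeLat} also reappear below.

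We note the limits of the result. It concerns the family~\eqref{eqn:H} as defined here, and we do not claim to treat every tetramer interaction considered in~\cite{HL}. The lower bound on $\mu$ says that the ground states are densely packed. The upper bound is the analogue of the scale-separation condition of~\cite{HeLat}: it makes a misaligned plate more costly than a gap in a lane. We prove nothing for larger $\mu$, or about non-periodic Gibbs measures.

\paragraph{Model and main results}

A \textbf{plate} is the set of four corners of a unit square of $\Z^3$. It has \textbf{normal} $i\in\{1,2,3\}$ if it is perpendicular to the basis vector $\ve_i$. A \textbf{configuration} $\sigma$ is a set of pairwise disjoint plates. The formal Hamiltonian is
\begin{equation}\label{eqn:H}
\mathcal H(\sigma)=-\mu|\sigma|-aN_{\mathrm{side}}(\sigma)-bN_{\mathrm{face}}(\sigma).
\end{equation}
Here $N_{\mathrm{side}}$ counts the edges of $\Z^3$ that join two distinct coplanar plates, and $N_{\mathrm{face}}$ counts the edges that join two parallel plates and are perpendicular to them. The model is invariant under all symmetries of $\Z^3$. Gibbs measures at inverse temperature $\beta$ are defined by the DLR equations. Such a measure is \textbf{periodic} if it is invariant under $(N\Z)^3$ for some $N\ge1$.

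A \textbf{phase} is one of the twelve triples $(i,j,r)$ with $i\ne j$ in $\{1,2,3\}$ and $r\in\{0,1\}$. A plate \textbf{conforms} to $(i,j,r)$ if its normal is $i$ and its two $x_j$-coordinates are $m,m+1$ with $m\equiv r\pmod2$. A function is \textbf{$A$-local} if it depends only on the plates that meet $A\subset\Z^3$.

\begin{theorem}[Smectic order]\label{thm:main}
Fix $a>0$, $b\ge0$, $-4(a+b)<\mu<10a+4b$, and $\theta>0$. There exist $\beta_0,C,c>0$ such that, for all $\beta\ge\beta_0$, the model has a Gibbs measure $\P_{3,1,0}$ with the following properties.
\begin{enumerate}
\item It is extremal and invariant under $2\Z\times\Z\times\Z$.
\item For every plate $P$,
\[
\P_{3,1,0}(P\in\sigma)=\begin{cases}\frac12-O(e^{-c\beta})&\text{if $P$ conforms to }(3,1,0),\\ O(e^{-c\beta})&\text{otherwise.}\end{cases}
\]
\item Let $\eps:=e^{-\beta(\mu/2+5a+4b)}$. If $f,g$ take values in $[-1,1]$, $f$ is $A$-local with $A$ finite, and $g$ is $B$-local, then
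\[
|\Cov_{\P_{3,1,0}}(f,g)|\le C\sum_{u\in A}\sup_{v\in B}\exp\Big\{-ce^{-\theta\beta}\big(|u_1-v_1|+\eps|u_2-v_2|+|u_3-v_3|\big)\Big\}.
\]
\end{enumerate}
The images of $\P_{3,1,0}$ under the symmetries of $\Z^3$ are twelve measures $\P_{i,j,r}$, one for each phase. Every periodic Gibbs measure is a convex combination of these.
\end{theorem}

\paragraph{Organization of the paper}

Section~\ref{sec:prelim} sets up the chessboard estimate and the percolation tools. Section~\ref{sec:estimates} contains the energy and entropy estimates. In Section~\ref{sec:sheets}, we show that the plates align and that each sheet breaks up into lanes. In Section~\ref{sec:alignment}, we show that all sheets choose the same lanes. In Section~\ref{sec:swap}, we carry out the cluster swapping and deduce Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

Constants $C,c>0$ depend only on $a,b,\mu,\theta$, and $o(1)$ refers to $\beta\to\infty$. We assume throughout that $\beta$ is large. Distances are in the sup-norm, and $*$-adjacent means at distance one. A \textbf{box} is a product of three integer intervals.

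\subsection{The shifted Hamiltonian}

Let $n_i(v)$ be the indicator that the site $v$ is covered by a plate of normal $i$. Put $J_i(e):=b$ if the edge $e$ is parallel to $\ve_i$, and $J_i(e):=a$ otherwise. A \textbf{vacancy} is an uncovered site. Expanding the squares shows that, up to a constant, \eqref{eqn:H} equals
\begin{equation}\label{eqn:shifted}
h\cdot\#\{\text{vacancies}\}+\sum_{i=1}^3\sum_{e=\{u,v\}}\frac{J_i(e)}2\big(n_i(u)-n_i(v)\big)^2,\qquad h:=\frac\mu4+a+b>0.
\end{equation}
We use this form from now on. A \textbf{broken link} is a pair $(e,i)$ whose term in~\eqref{eqn:shifted} is nonzero. A \textbf{defect} is a vacancy, of energy $h$, or a broken link, of energy $J_i(e)/2$. The energy of a box is the total energy of the defects inside it. A \textbf{pattern} $\Gamma$ is a finite set of possible defects. We write $E(\Gamma)$ for its energy and say that it \textbf{occurs} if all its elements are defects of $\sigma$.

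Three energies play a role:
\[
\Es:=h+2a+b,\qquad \Eg:=2h+3a+2b,\qquad \Em:=10a+6b.
\]
Among plates of a common normal, these are the energies of a single vacancy, of a \textbf{gap} (two adjacent vacancies in a plane parallel to the plates), and of a misaligned plate. Note that $\eps=e^{-\beta\Eg}$ and $2\Es=\Eg+a$. The upper bound on $\mu$ is equivalent to $\Eg<\Em$.

Since defect energies take finitely many positive values, we may fix $\gamma>0$ and $K_1<\infty$ with the following property. For $E\in\{\Eg,\Em\}$, every pattern of energy greater than $E$ contains a pattern with at most $K_1$ elements and energy at least $E+\gamma$.

\subsection{Reflection positivity and the chessboard estimate}

Let $\P_M$ be the Gibbs measure on the torus of side $M$, where $M$ runs through the factorials, and let $Z_M$ be its partition function. Consider a reflection in a pair of antipodal planes that bisect edges. Given the plates that straddle these planes, the two halves of the torus interact only through terms $-J_i(e)n_i(u)n_i(v)$, with $u,v$ mirror images and $J_i(e)\ge0$. Hence $\P_M$ is reflection positive for functions of the plates that meet one half.

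For a box $R$, let $T^R$ be the group generated by the reflections in the planes that bisect the edges leaving $R$. For an $R$-local event $F$, we call $\bigcap_{\tau\in T^R}\tau F$ the \textbf{dissemination} of $F$, and set
\[
\|F\|_{R,M}:=\P_M\Big(\bigcap_{\tau\in T^R}\tau F\Big)^{|R|/M^3},\qquad \|F\|_R:=\limsup_{M\to\infty}\|F\|_{R,M}.
\]
Reflection positivity has two standard consequences~\cite{FILS}, \cite[Section~3]{HP}. The quantity $\|\cdot\|_{R,M}$ is subadditive, and $\P_M(\bigcap_\tau\tau F_\tau)\le\prod_\tau\|F_\tau\|_{R,M}$ for $R$-local events $F_\tau$ placed in distinct images $\tau R$.

Suppose that $R'\subset R$, that each side of $R'$ divides the corresponding side of $R$, and that $F$ is $R'$-local. Then
\begin{equation}\label{eqn:subblock}
\|F\|_R\le\|F\|_{R'}^{1/8}.
\end{equation}
Indeed, one eighth of the elements of $T^R$ are translations, and these belong to $T^{R'}$.

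Call a measure \textbf{admissible} if it has the form $\nu(\,\cdot\mid T)$, where $\nu$ is a periodic Gibbs measure and $T$ is an event of positive probability that is invariant under $(N\Z)^2\times\{0\}$ for some $N$. The following is a conditional version of~\cite[Proposition~3.8]{HP}.

\begin{proposition}[Infinite-volume chessboard estimate]\label{prop:chess}
Let $\P$ be admissible, $A\subset T^R$ be finite, and $(F_\tau)_{\tau\in A}$ be $R$-local events. Then $\P(\bigcap_{\tau\in A}\tau F_\tau)\le\prod_{\tau\in A}\|F_\tau\|_R$.
\end{proposition}

\begin{proof}
Let $F$ be the intersection, $q$ the product, and $q'>q$. Choose $N$ so that translations by $(N\Z)^3$ preserve $\nu$, belong to $T^R$, and carry the boxes $\tau R$, $\tau\in A$, to pairwise disjoint boxes. Consider the $m\sim(M/N)^3$ translates of $F$ that lie well inside a cube of side $M$, and let $X$ be the number of them that occur. For large $M$ and $s>0$, the chessboard estimate gives $\P_M((1+s)^X)\le(1+sq')^m$.

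Deleting the plates near the boundary of the cube changes the energy by $O(M^2)$ and is $e^{O(M^2)}$-to-one. Thus the law of $X$ under $\nu$ is at most $e^{O(M^2)}$ times its law under $\P_M$. By Jensen's inequality,
\[
(1+s)^{m\nu(F)}\le e^{O(M^2)}(1+sq')^m.
\]
Letting $M\to\infty$, $s\to0$, and $q'\to q$ gives $\nu(F)\le q$.

The same bound shows that any $k$ of the translates occur together with $\nu$-probability at most $q^k$. Enlarge $N$ so that $(N\Z)^2\times\{0\}$ preserves $T$. By the ergodic theorem, the frequency of $F$ along this lattice converges to a limit $Y$ with $\nu(F\cap T)=\nu(Y\mathbf 1_T)$. Since $\nu(Y^k)\le q^k$ for all $k$, we have $Y\le q$ almost surely.
\end{proof}

\subsection{Rare sets}

As in~\cite{HP}, a random set $B$ is \textbf{$p$-rare} if $\P(A\subset B)\le p^{|A|}$ for all finite $A$.

\begin{lemma}\label{lem:Peierls}
The following hold when $p$ is smaller than an absolute constant.
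\begin{enumerate}
\item If $B\subset\Z^2$ is $p$-rare, then $\Z^2\setminus B$ almost surely has a unique infinite component. A point outside this component lies in $B$ or is surrounded by a $*$-circuit in $B$. For a given point, this has probability at most $Cp$.
\item Let $B\subset\Z^3$ be $p$-rare, and let $\widehat B$ be the union of the bounding boxes of its $*$-components. The probability that a $*$-path in $\widehat B$ joins a given point to distance $n$ is at most $e^{-n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first item is the Peierls argument. In the second, the components are almost surely finite, and a component of size $s$ has a bounding box with sides at most $s$. A path yields distinct components, of sizes $s_1,\dots,s_m$ with sum $s>n$, such that the first bounding box contains the given point and consecutive bounding boxes touch. The $k$th component has at most $C^{s_k}$ shapes and $(2s_{k-1}+2s_k+1)^3$ positions relative to the previous one, where $s_0:=0$. Hence there are at most $C^s$ sequences of total size $s$, and each lies in $B$ with probability at most $p^s$.
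\end{proof}

\section{Energy and entropy estimates}\label{sec:estimates}

Decreasing $\theta$ strengthens Theorem~\ref{thm:main}, so we may assume that
\[
\theta<\min\Big\{\frac{\gamma}{12K_1+16},\ \frac{c_1}2,\ a,\ \frac{\Eg}2\Big\},\qquad\text{where } c_1:=\frac{\gamma}{3\cdot30^3}.
\]
Set $\delta:=\theta/(20(\Em+\gamma))$. We fix three length scales $w\le\ell\le L$, all powers of two, that are within a factor of two of
\[
w\approx e^{\theta\beta},\qquad \ell\approx\eps^{-1}w^{-1/2},\qquad L\approx\eps^{-1}w.
\]
The typical distance between gaps in a lane will be $\eps^{-1}$, which lies between $\ell$ and $L$.

\subsection{Defects}

We begin with a lower bound on the partition function:
\begin{equation}\label{eqn:Z}
Z_M\ge e^{\eps M^3/20}\qquad\text{for large }M.
\end{equation}
To see it, cut the torus into $2\times s\times1$ boxes, where $s$ is even and $\eps^{-1}\le s<\eps^{-1}+2$. Fill each box with plates of normal $3$, leaving either no gap or two gaps. The latter can be done in $\binom{s/2+1}2\ge s^2/8$ ways, and each gap costs at most $\Eg$. Hence $Z_M\ge(9/8)^{M^3/(2s)}$, which implies~\eqref{eqn:Z}.

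The next lemma uses the averaging over shifted grids from~\cite[Section~4.2]{HeLat}.

\begin{lemma}\label{lem:energy}
For every admissible $\P$ and every pattern $\Gamma$, $\P(\Gamma\text{ occurs})\le e^{-\beta(1-\delta)E(\Gamma)}$.
\end{lemma}

\begin{proof}
Fix an integer $n\ge2/\delta$. Each defect lies inside a cube for a fraction at least $1-1/n$ of the $n^3$ grids of cubes of side $n$. Choose a grid whose cubes contain at least that fraction of $E(\Gamma)$. Let $\Gamma_R\ne\emptyset$ be the part of $\Gamma$ in the cube $R$. A site has $13$ possible states and $Z_M\ge1$, so
\[
\|\Gamma_R\text{ occurs}\|_R\le13^{n^3}e^{-\beta E(\Gamma_R)}\le e^{-\beta(1-1/n)E(\Gamma_R)}.
\]
Now apply Proposition~\ref{prop:chess}.
\end{proof}

\begin{lemma}\label{lem:local}
There is a constant integer $K_0\ge1$ such that the following holds. Let $Q$ be a sufficiently large cube of energy at most $\Em$, and let $Q^-$ consist of its sites at distance greater than $K_0+2$ from its complement.
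\begin{enumerate}
\item There is a \textbf{dominant normal} $i$ such that $n_i=1$ on all but at most $K_0$ sites of $Q$.
\item If a plate $P\in\sigma$ of another normal meets $Q^-$, then a pattern of energy $\Em$ occurs in $Q$ within distance $K_0+2$ of $P$. In the two planes perpendicular to $\ve_i$ that meet $P$, all sites of $Q^-\setminus P$ have $n_i=1$.
\item If the energy of $Q$ is at most $\Eg$, then all plates meeting $Q^-$ have normal $i$. Any two vacancies of $Q^-$ in the same plane perpendicular to $\ve_i$ form a gap. For such a gap, a pattern of energy $\Eg$ occurs in $Q$ within distance $K_0+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
At most $K:=2\Em/a$ broken links in $Q$ have $J_j(e)=a$. Take a square section of $Q$ perpendicular to $\ve_j$ in which $n_j$ has $k$ broken links. All its unbroken rows and columns carry the same value of $n_j$, so $n_j$ takes this majority value at all but $k^2$ sites.

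Two sections with different normals cannot both have majority value $1$, because they share a line of more than $2K^2$ sites. So there is an $i$ such that, for each $j\ne i$, at most $K^2$ sites of $Q$ have $n_j=1$. There are at most $\Em/h$ vacancies, and the first item follows.

Consider an axis-parallel line that passes within distance one of $Q^-$. On this line, a maximal run of sites with $n_i=0$, or with $n_j=1$ for some $j\ne i$, has length at most $K_0$. If the run comes within distance one of $Q^-$, the corresponding field therefore changes value at both of its ends, inside $Q$.

For the second item, let $P$ have normal $j$. For $n_j$, use the four lines in the plane of $P$ and the four normal lines through $P$. They give energy $4a+4b$. For $n_i$, use three lines in each of the two planes perpendicular to $\ve_i$ that meet $P$, and the two lines through $P$ parallel to $\ve_i$. They give $6a+2b$. The total is $\Em$. A further site with $n_i=0$ in one of these planes would lie on an unused line and add energy $a$, which is impossible.

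For the third item, the first claim follows from $\Eg<\Em$. Two non-adjacent vacancies in one plane cost at least $2h+4a+2b$ if they lie in different runs within that plane. If they lie in the same run, the cost is at least $3h+3a+2b$. Both numbers exceed $\Eg$. The same count gives $\Eg$ for a gap.
\end{proof}

\subsection{Sticks}

A \textbf{sheet} is a plane $\Z^2\times\{z\}$. Within a sheet, we call $\ve_1$ horizontal and $\ve_2$ vertical. The plates that lie in the sheet are its \textbf{tiles}, and the sites not covered by tiles are \textbf{holes}. A \textbf{plaquette} is a $2\times2$ square of sites in the sheet. A horizontal \textbf{line} is the sequence of plaquettes spanned by two consecutive rows, and vertical lines are defined likewise.

For a plaquette $\pi$, let $\sH(\pi)=1$ if exactly one of its two horizontal edges is contained in a tile, and $\sH(\pi)=0$ otherwise. Define $\sV(\pi)$ in the same way with the vertical edges. These variables encode the sticks of~\cite{HP}, and they have three properties.
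\begin{enumerate}
\item[(S1)] $\sH(\pi)$ and $\sV(\pi)$ are not both $1$. Indeed, if a horizontal and a vertical edge of $\pi$ lie in tiles, then $\pi$ is a tile.
\item[(S2)] $\sH$ differs on two consecutive plaquettes of a horizontal line if and only if exactly one of their two common sites is a hole. This holds because a covered site lies on exactly one horizontal tile edge. The same is true of $\sV$ on vertical lines.
\item[(S3)] If the eight neighbors of a hole are covered by tiles, then $\sH=1$ on one of the two plaquettes to its left. Otherwise, by (S2), $\sH=1$ on both plaquettes to its right and $\sV=1$ on one of them, contradicting (S1).
\end{enumerate}

Let $R$ be a rectangle in a sheet. A \textbf{vertical stick} of $R$ is a vertical line that has plaquettes in $R$, with $\sV=1$ on all of them. Horizontal sticks are defined likewise with $\sH$. By (S1), $R$ cannot have sticks of both directions. We say that $R$ is vertically or horizontally \textbf{divided} if it has at least two sticks of that direction. Asking for two sticks gives a fourth property.
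\begin{enumerate}
\item[(S4)] Two divided rectangles that differ by a unit translation are divided in the same direction.
\end{enumerate}
For example, suppose that the translation is horizontal and one rectangle is vertically divided. Then one of its sticks is also a stick of the other. The case of a vertical translation is symmetric.

We call $R$ \textbf{undivided} if all plates meeting it have normal $3$ and it is not divided. This event is $R$-local.

\begin{proposition}\label{prop:sticks}
Let $R$ be an $s_1\times s_2\times1$ box with $w\le s_1,s_2\le\ell$ and $w\ell\le s_1s_2\le2w\ell$. Then $\|R\text{ is undivided}\|_R\le e^{-c\sqrt w}$. If $R'$ is a $1\times L\times1$ box, then $\|R'\text{ has no hole}\|_{R'}\le e^{-cw}$.
\end{proposition}

\begin{proof}
Both disseminations contain only plates of normal $3$. Given the vacancies, the tile edges are determined by one bit for each row and each column of each sheet. So at most $2^{2M^2}$ such configurations have a given vacancy set. The second bound now follows from~\eqref{eqn:Z}.

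For the first, assume by symmetry that $s_1\le s_2$. By subadditivity, and at the price of a factor $s_1s_2$, we may fix one line of each direction in $R$ and bound instead the event $F$ that all plates meeting $R$ have normal $3$ and no other line is a stick. Call a line of the torus \textbf{exceptional} if it is an image of a fixed line or straddles the boundary of the images of $R$. In the dissemination of $F$, $\sH$ vanishes somewhere in each image of $R$ along every non-exceptional horizontal line, and likewise for $\sV$. By (S2), if we start from a plaquette with $\sH=1$ on such a line and move in either direction, we meet a vacancy within $2s_1$ steps. For $\sV$, we meet one within $2s_2$ steps.

\emph{Islands.} Split the vacancy set into its $*$-components in three dimensions, which we call islands. The energy is a sum of terms $E(I)\ge h|I|$ over the islands $I$. An island is \textbf{thin} if it has at most one site in each sheet, and \textbf{bulky} if it is neither thin nor a gap. Among islands of bounded size, the thin ones have energy at least $\Es$ and the bulky ones at least $\Eg+\gamma$. For larger islands we use $E(I)\ge h|I|$. It follows that the sum of $2^{|I|}e^{-\beta E(I)}$ over the islands containing a given site is at most
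\begin{equation}\label{eqn:islands}
Ce^{-\beta\Es}\ \text{ (thin)},\qquad C\eps\ \text{ (gaps)},\qquad C\eps e^{-\beta\gamma}\ \text{ (bulky)}.
\end{equation}

\emph{A forest.} Take first coordinates in $[0,M)$. A thin island is \textbf{anchored} if it has a site on an exceptional horizontal line or a site with first coordinate at most $2s_1$. A gap is anchored if it has a site on any exceptional line.

Given a thin island that is not anchored, consider one of its leftmost sites. By (S3), there is a vacancy in the same sheet, strictly to the left, within $2s_1$ columns and one row. We declare its island to be the parent. The leftmost coordinate decreases at each such step, so no cycle arises.

Next, consider a gap that is not anchored and has no thin child. By (S2), a horizontal gap changes $\sV$ on the vertical line that contains only its left site. So another island has a site within one column and $2s_2$ rows of the gap. For a vertical gap, we find in the same way another island within one row and $2s_1$ columns. We declare this island to be the parent. Any cycle now consists of two or more such gaps, and we delete one edge from each cycle. The result is a forest in which every root is anchored, bulky, or a gap with at least one child.

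\emph{Summation.} By~\eqref{eqn:islands}, the possible children attached to a given site have total weight, including the factor $2^{|I|}$, at most
\[
\eta:=C\big(s_1e^{-\beta\Es}+s_2\eps\big)\le C\big(w^{1/4}e^{-\beta a/2}+w^{-1/2}\big)=o(1).
\]
Here we used $s_1\le\sqrt{2w\ell}$ and $2\Es=\Eg+a$. By induction on the depth, the possible families of descendants of an island $I$ have total weight at most $e^{\eta|I|}\le2^{|I|}$. For a gap, the nonempty families have total weight at most $C\eta$.

The thin roots with small first coordinate contribute $O(M^2)$. The remaining trees contribute, for each image of $R$, at most
\[
C\eta+Cs_1s_2\eps e^{-\beta\gamma}+Cs_1s_2\eps\eta=o(\eps s_1s_2),
\]
where the three terms correspond to the three kinds of root. The sum over forests is at most the exponential of the sum over trees. Comparing with~\eqref{eqn:Z} gives $\|F\|_R\le e^{-\eps s_1s_2/25}$. Since $\eps s_1s_2\ge c\sqrt w$, the factor $s_1s_2$ is absorbed.
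\end{proof}

\section{Symmetry breaking within a sheet}\label{sec:sheets}

\subsection{Regular cells}

Partition $\Z^3$ into $w\times L\times w$ boxes, called \textbf{cells}, with a corner at the origin. We index the cells by $\Z^3$. For a cell $\fc$, let $\fc^+$ and $\fc^*$ be the concentric unions of $3^3$ and $5^3$ cells. The \textbf{test cubes} of $\fc$ are the cubes of side $10w$ that meet $\fc^*$.

We say that $\fc$ is \textbf{stiff} if $\fc^*$ contains an undivided $w\times\ell\times1$ box or a $1\times L\times1$ box without a hole. It is \textbf{regular} if it is not stiff and each test cube has energy at most $\Eg$. For a pair $(\sigma,\sigma')$, the cell is \textbf{jointly regular} if it is stiff in neither configuration and, in each test cube, the two energies add up to at most $\Eg$. Set $p:=e^{-c_1\beta}$.

\begin{proposition}\label{prop:rare}
Let $\P,\P'$ be admissible and $A$ be a finite set of cells. Let $\Gamma$ be a pattern, possibly empty, with no element inside a test cube of a cell in $A$. Then
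\[
\P(\Gamma\text{ occurs and no cell of $A$ is regular})\le e^{-\beta(1-2\delta)E(\Gamma)}p^{|A|}.
\]
Under $\P\otimes\P'$, the set of cells that are not jointly regular is $p$-rare.
\end{proposition}

\begin{proof}
Proposition~\ref{prop:sticks}, \eqref{eqn:subblock}, and subadditivity give $\|\fc\text{ is stiff}\|_{\fc^*}\le e^{-w^{1/3}}$. Choose $A'\subset A$ in a single coset of $(30\Z)^3$, with $|A'|\ge|A|/30^3$. Test cubes of distinct cells of $A'$ are disjoint, and the boxes $\fc^*$ are related by translations in $T^{\fc^*}$.

Each irregular cell is stiff, or one of its test cubes contains an occurring pattern with at most $K_1$ elements and energy at least $\Eg+\gamma$. There are at most $Cw^{3K_1+3}\eps^{-1}$ such patterns per cell. Fix the set of stiff cells in $A'$ and a pattern for each of the others. Let $F$ be the event that these patterns and $\Gamma$ occur, and $G$ the event that the chosen cells are stiff. We use $\P(F\cap G)\le\P(F)^{1-\delta}\P(G)^\delta$, and apply Lemma~\ref{lem:energy} to $F$ and Proposition~\ref{prop:chess} to $G$. After summing over the choices, $\Gamma$ contributes at most $e^{-\beta(1-2\delta)E(\Gamma)}$, and each cell of $A'$ contributes at most
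\[
Cw^{3K_1+3}\eps^{-1}e^{-\beta(1-2\delta)(\Eg+\gamma)}+e^{-\delta w^{1/3}}\le2e^{-\beta\gamma/2}\le p^{30^3}.
\]
For a pair, each pattern is split between $\sigma$ and $\sigma'$, and a cell may be stiff in either configuration. By independence, the same estimate applies with different constants, which are absorbed into $p^{30^3}$.
\end{proof}

For $j\in\{1,2\}$ and $r\in\{0,1\}$, a \textbf{$(j,r)$-domino} is a pair $\{v,v+\ve_j\}$ with $v_j\equiv r\pmod2$. A sheet is \textbf{$(j,r)$-columnar} in a region if every $(j,r)$-domino of the sheet that meets the region is either contained in a tile or a gap. A \textbf{lane} is then a maximal strip of width two formed by such dominoes.

\begin{lemma}\label{lem:structure}
If $\fc$ is regular, then all plates meeting $\fc^*$ have the same normal. Suppose that this normal is $3$, and fix a sheet meeting $\fc^*$. Then all its $w\times\ell$ rectangles in $\fc^*$ are divided in the same direction. If that direction is vertical, the sheet is $(1,r)$-columnar in $\fc^+$ for some $r$.
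\end{lemma}

\begin{proof}
The first claim follows by applying Lemma~\ref{lem:local} to overlapping test cubes. The second follows from (S4).

Suppose that the direction is vertical. Then no $w-1$ consecutive plaquettes of a horizontal line in $\fc^*$ all have $\sH=1$. Let $\pi$ be a plaquette that meets $\fc^+$ and has $\sH(\pi)=1$. By (S2), its line contains two vacancies in different columns, one on each side of the center of $\pi$ and both within distance $w$. By Lemma~\ref{lem:local}, they form a gap. So a horizontal edge of $\pi$ is a gap.

Now let $v\in\fc^+$ be a vacancy of the sheet. By Lemma~\ref{lem:local}, one of the sites $v\pm\ve_2$ is covered. By (S2), some plaquette containing $v$ has $\sH=1$. The gap that this provides contains $v$, again by Lemma~\ref{lem:local}.

Thus each row is partitioned, within $\fc^+$, into horizontal gaps and tile edges, and so has a parity. Consecutive rows have the same parity because $\sH=0$ away from the gaps.
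\end{proof}

\subsection{Normals and labels}

A \textbf{stratum} is the set of cells with a given third index. By Proposition~\ref{prop:rare} and Lemma~\ref{lem:Peierls}, the regular cells of each stratum almost surely have a unique infinite component. We call it the \textbf{core}. Under every admissible measure, a given cell lies in the core with probability at least $1-Cp$.

For adjacent regular cells, the boxes $\fc^+$ overlap. So the normal is constant on each core. If it equals $3$, then each sheet of the stratum has a single direction of division along the core, and in the vertical case a single parity. The positions at which one of two consecutive strata is irregular form a $2p$-rare set. Hence consecutive cores contain adjacent cells, and all cores have the same normal.

From now on, we call $\nu$ an \textbf{ergodic state} if it is a Gibbs measure that is invariant and ergodic under $(N\Z)^3$ for some multiple $N$ of $L$. The common normal $i$ is then almost surely constant. By Lemma~\ref{lem:energy}, it is characterized by $\nu(n_i(v)=1)\ge3/4$ for all $v$. In particular, it does not depend on how the cells are oriented, and after permuting the coordinates we may assume that $i=3$.

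We call the above partition into cells the \textbf{first grid}. Exchanging $x_1$ and $x_2$ gives the \textbf{second grid}, to which all our results also apply.

\begin{proposition}\label{prop:labels}
Let $\nu$ be an ergodic state with normal $3$. Almost surely, each sheet $z$ has a \textbf{label} $\lambda_z=(j,r)$ such that it is $(j,r)$-columnar in $\fc^+$ for every core cell $\fc$ of the $j$th grid that meets it.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:structure} and its analogue for the second grid, it suffices to show that the two grids give sheet $z$ the same direction. Suppose that the event $T$ that they differ has positive probability. Then $\P:=\nu(\,\cdot\mid T)$ is admissible.

Write $\ell=2^nw$. In sheet $z$, let $R_k$ and $R_k'$ be the rectangles with lower-left corner $(0,0,z)$ and dimensions $2^kw\times2^{-k}\ell$ and $2^{k+1}w\times2^{-k}\ell$. With $\P$-probability $1-o(1)$, the following all hold.
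\begin{itemize}
\item In both grids, the cell of $(0,0,z)$ lies in the core.
\item Every cube of side $10w$ that meets $\bigcup_{k<n}R_k'$ has energy at most $\Eg$. By Lemma~\ref{lem:energy}, this fails with probability at most $Cn\ell w^{3K_1+1}e^{-\beta(1-\delta)(\Eg+\gamma)}=o(1)$.
\item For $k<n$, neither $R_k'$ nor any translate of $R_k$ or $R_{k+1}$ inside it is undivided. This follows from Proposition~\ref{prop:sticks} and a union bound.
\end{itemize}
On this event, Lemma~\ref{lem:local} shows that all plates meeting these rectangles have normal $3$. So the rectangles are divided.

A horizontal stick of $R_k'$ is a stick of $R_k$. A vertical stick of $R_k'$ is a stick of some translate of $R_k$ inside $R_k'$, and by (S4) all these translates have the direction of $R_k$. Hence $R_k$ and $R_k'$ have the same direction. Symmetrically, so do $R_k'$ and $R_{k+1}$. Thus the $w\times\ell$ rectangle $R_0$ and the $\ell\times w$ rectangle $R_n$ have the same direction, which contradicts the definition of $T$.
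\end{proof}

\section{Alignment of the sheets}\label{sec:alignment}

\begin{proposition}\label{prop:align}
Let $\nu$ be an ergodic state with normal $3$. Then $\lambda_z=\lambda_{z+1}$ almost surely, for every $z$.
\end{proposition}

The proof counts upright plates that straddle the two sheets. Such plates are unusually scarce between sheets with different labels. Reflecting one sheet produces equal labels and preserves the scarcity, and we show that this is very unlikely.

By symmetry, it suffices to treat the case $\lambda_z=(1,r)$. Partition sheet $z$ into the \textbf{slots}
\[
\{r+2m,r+2m+1\}\times\{k\ell,\dots,(k+1)\ell-1\}\times\{z\},\qquad m,k\in\Z.
\]
A slot is \textbf{full} if it is covered by tiles that lie in its lane. Its \textbf{bridge} is the plate of normal $2$ formed by the two sites in its middle row $k\ell+\ell/2$ and the two sites above them in sheet $z+1$. The slot is \textbf{marked} if its bridge belongs to $\sigma$ and the $K_0$ rows of the slot that follow the middle row are covered by tiles. Both properties depend only on the plates that meet the slot. Set
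\[
q:=(\ell/5)^2\eps^2e^{-\beta\Em}\ge cw^{-1}e^{-\beta\Em}.
\]
For a multiple $n$ of $\ell$, let $R_n$ be an $n\times n\times1$ box that is a union of slots. Let $F_n$ be the event that at least nine tenths of its slots are full and at most a fraction $q/10$ are marked.

\begin{lemma}\label{lem:bridges}
For fixed $\beta$, $\|F_n\|_{R_n}\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
In the dissemination of $F_n$, the sheets are grouped into pairs $(z+2k,z+2k+1)$. Each slot in the lower sheet of a pair faces a slot in the upper sheet, and the two have the same bridge. Let $S:=M^3/(4\ell)$ be the number of these double slots. At least $0.8S$ of them are full in both sheets, and at most $qS/10$ have a marked lower slot.

We can mark a full double slot as follows. In each of its two sheets, consider the tile that covers the middle row. Choose another tile inside the slot, on the side into which the first tile protrudes, and more than $K_0+1$ rows from the middle. There are at least $\ell/5$ choices. Remove it, and move the intervening tiles, including the first one, by one step towards the freed space. This vacates the middle row and creates one gap. Once this is done in both sheets, insert the bridge.

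The energy increases by at most $\Em+2\Eg$. So the results have total weight at least $q$ times the original weight. The operation can be undone if the double slot is known. Operations on different double slots are compatible, their energy bounds add, and they do not change whether any other slot is marked.

Apply the operation to $m:=\lceil qS/10\rceil$ full double slots, in all possible ways. Each resulting configuration has at most $2m$ marked lower slots, so it arises at most $\binom{2m}m\le4^m$ times. For large $M$, the probability of the dissemination is therefore at most
\[
4^m\Big[\binom{\lceil0.8S\rceil}mq^m\Big]^{-1}\le\Big(\frac{4m}{0.8Sq}\Big)^m\le\Big(\frac47\Big)^m.
\]
Hence $\|F_n\|_{R_n}\le(4/7)^{qn^2/(40\ell)}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:align}]
Suppose that $T:=\{\lambda_z=(1,r),\ \lambda_{z+1}=\lambda'\}$ has positive probability for some $\lambda'=(j',r')\ne(1,r)$. Let $\P:=\nu(\,\cdot\mid T)$. We show that, uniformly over slots,
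\begin{equation}\label{eqn:slots}
\P(\text{the slot is not full})=o(1),\qquad\P(\text{the slot is marked})=o(q).
\end{equation}
By Markov's inequality, this gives $\P(F_n)\ge1/2$ for all $n$, which contradicts Proposition~\ref{prop:chess} and Lemma~\ref{lem:bridges}.

If the slot meets a core cell of the first grid and is not full, then it contains a gap. By Lemma~\ref{lem:local}, a pattern of energy $\Eg$ occurs near that gap. So the first probability in~\eqref{eqn:slots} is at most $Cp+C\ell\eps^{1-\delta}=o(1)$.

Now suppose that the slot is marked. Let $P$ be its bridge and $Q$ a cube of side $200w$ centered at $P$. By Lemma~\ref{lem:energy}, the probability that $Q$ has energy greater than $\Em$ is at most
\[
Cw^{3K_1}e^{-\beta(1-\delta)(\Em+\gamma)}=o(q).
\]
Otherwise Lemma~\ref{lem:local} applies. The dominant normal is $3$, because the marked slot contains more than $K_0$ sites of $Q$ covered by tiles. So one of a bounded number of patterns $\Gamma$ of energy $\Em$ occurs within distance $K_0+2$ of $P$. Moreover, the only holes of sheet $z+1$ in $Q^-$ are the two sites of $P$, which form a $(1,r)$-domino $D$.

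Fix $v\in D$ and let $v_\pm:=v\pm50w\ve_{j'}$. We claim that one of the cells of $v_\pm$ in the $j'$th grid lies outside the core. If not, both sites lie in $\lambda'$-dominoes contained in tiles. The segment between them is covered by tiles except on $D$, and each of these tiles meets the line through $v_\pm$ in two consecutive sites. By parity, $D$ must then be a $\lambda'$-domino, which it is not.

Hence one of these two cells is irregular or is surrounded in its stratum by a $*$-circuit of irregular cells. Call a cell \emph{far} if none of its test cubes contains an element of $\Gamma$. The cells of $v_\pm$ are far, and so are all cells beyond them in the directions $\pm\ve_{j'}$. At most a constant number $k_0$ of cells are not far. So a surrounding circuit of length $k$ has at least $\max\{1,k-k_0\}$ far cells. By Proposition~\ref{prop:rare}, the probability of this case is at most
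\[
Ce^{-\beta(1-2\delta)\Em}\sum_{k\ge1}C^kp^{\max\{1,k-k_0\}}\le Cw^{1/10}p\,e^{-\beta\Em}.
\]
This is $o(q)$ because $\theta<c_1/2$.
\end{proof}

By ergodicity, the common label $(j,r)$ is almost surely constant. Using Lemma~\ref{lem:energy} for vacancies, we conclude that every ergodic state $\nu$ has a unique phase $(i,j,r)$ such that
\begin{equation}\label{eqn:phase}
\nu\big(v\text{ is covered by a plate conforming to }(i,j,r)\big)\ge1-Cp-e^{-\beta(1-\delta)h}\qquad\text{for all }v.
\end{equation}
This characterization does not refer to the grids, so it transforms naturally under the symmetries of $\Z^3$.

\section{Absence of further symmetry breaking}\label{sec:swap}

\subsection{Cluster swapping}

We adapt the construction of~\cite[Section~5.1]{HeLat} to plates. For configurations $\sigma,\sigma'$, write $d_i:=n_i^\sigma-n_i^{\sigma'}$. Let $\Delta$ be the graph on $\Z^3$ whose edges are the lattice edges $\{u,v\}$ such that
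\[
\{u,v\}\text{ lies in a plate of }\sigma\triangle\sigma',\qquad\text{or}\qquad d_i(u)d_i(v)\ne0\text{ for some }i.
\]
Its components are called \textbf{clusters}. We write $A\leftrightarrow B$ if some cluster meets both $A$ and $B$.

\begin{proposition}[Cluster swapping]\label{prop:swap}
Let $\nu,\nu'$ be Gibbs measures such that all clusters are finite $\nu\otimes\nu'$-almost surely. Then $\nu=\nu'$, this measure is extremal, and
\[
|\Cov_\nu(f,g)|\le2(\nu\otimes\nu)(A\leftrightarrow B)
\]
for $f,g$ as in Theorem~\ref{thm:main}.
\end{proposition}

\begin{proof}
Let $U$ be the union of the clusters that meet the finite set $A$. Exchange between $\sigma$ and $\sigma'$ all plates of $\sigma\triangle\sigma'$ that lie in $U$. Each plate of $\sigma\triangle\sigma'$ lies in a single cluster, so this exchanges the states of all sites in $U$ and changes no other site. The result is again a pair of configurations. The sums $n_i^\sigma+n_i^{\sigma'}$ are unchanged, and $d_i$ changes sign on $U$. Hence $\Delta$ is unchanged and the operation is an involution.

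The total number of vacancies is preserved. Writing $\nabla$ for the difference across an edge $\{u,v\}$, we have
\[
2(\nabla n_i^\sigma)^2+2(\nabla n_i^{\sigma'})^2=\big(\nabla(n_i^\sigma+n_i^{\sigma'})\big)^2+d_i(u)^2+d_i(v)^2-2d_i(u)d_i(v).
\]
Only the last term can change, and only if exactly one endpoint lies in $U$. In that case the edge is not in $\Delta$, so the term vanishes. The combined energy is therefore preserved.

For a fixed finite set $U_0$, the event $\{U=U_0\}$ is local, and on it the operation is a local, energy-preserving bijection. By the DLR equations, the operation preserves $\nu\otimes\nu'$. It exchanges $f(\sigma)$ and $f(\sigma')$, so $\nu=\nu'$. It does not change $g(\sigma)$ unless $A\leftrightarrow B$. Since $\Cov_\nu(f,g)$ is the expectation of $(f(\sigma)-f(\sigma'))g(\sigma)$, the covariance bound follows. Taking $B$ to be the complement of a large box shows that the tail $\sigma$-algebra is trivial.
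\end{proof}

\subsection{The clusters are almost surely finite}

Let $\nu,\nu'$ be ergodic states of phase $(3,1,0)$, and sample $(\sigma,\sigma')$ from $\nu\otimes\nu'$. By Proposition~\ref{prop:align}, all sheets of both samples have label $(1,0)$. We use the first grid. A cell is \textbf{sealed} if it is jointly regular and lies in the cores of both samples.

\begin{lemma}\label{lem:sealed}
A cluster that meets a sealed cell $\fc$ is contained in $\fc^+$.
\end{lemma}

\begin{proof}
Let $u\in\fc$, and let $\Lambda$ be the part in $\fc^+$ of the lane through $u$. In both samples, the sheet of $u$ is $(1,0)$-columnar in $\fc^+$, and all plates meeting $\fc^*$ have normal $3$. Consider an edge of $\Delta$ with an endpoint in $\Lambda$.

If the edge lies in a plate, then that plate is a tile in the lane. Otherwise, each endpoint is a vacancy of exactly one sample. The endpoint in $\Lambda$ then belongs to a gap, which accounts for energy $\Eg$ in a test cube by Lemma~\ref{lem:local}. Joint regularity rules out any other vacancy nearby, in either sample. So the edge is that gap. It follows that no edge of $\Delta$ leaves $\Lambda$ sideways, and that consecutive rows of $\Lambda$ are joined only by tiles.

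Since $\fc$ is not stiff, $\sigma$ has a gap in the first third of $\Lambda$ and another in the last third. The row of such a gap meets no tile of $\sigma$ and at most one tile of $\sigma'$. It is therefore disconnected from one of its two neighboring rows. The cluster of $u$ lies between these two cuts.
\end{proof}

\begin{proposition}\label{prop:decay}
For all $u\in\Z^3$ and $B\subset\Z^3$,
\[
(\nu\otimes\nu')(\{u\}\leftrightarrow B)\le C\sup_{v\in B}\exp\Big\{-\frac13\Big(\frac{|u_1-v_1|}w+\frac{|u_2-v_2|}L+\frac{|u_3-v_3|}w\Big)\Big\}.
\]
In particular, all clusters are almost surely finite.
\end{proposition}

\begin{proof}
Let $W$ be the set of cells that are not jointly regular. It is $p$-rare by Proposition~\ref{prop:rare}. A cell outside $\widehat W$ is not surrounded in its stratum by a $*$-circuit in $W$, since the bounding box of the circuit would contain it. So it is joined to infinity in its stratum by jointly regular cells. These are regular in both samples, and hence the cell is sealed.

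Suppose that the cluster of $u$ reaches a cell at distance $n\ge3$ from the cell of $u$. By Lemma~\ref{lem:sealed}, it meets no sealed cell. The cells it meets therefore contain a $*$-path in $\widehat W$ from the cell of $u$ to distance $n$. By Lemma~\ref{lem:Peierls}, this has probability at most $e^{-n}$. Converting distances between cells to distances between sites gives the claim.
\end{proof}

\subsection{Deduction of Theorem~\ref{thm:main}}

A subsequential limit of the torus measures is a periodic Gibbs measure. By the ergodic decomposition~\cite[Theorem~14.17]{Georgii}, every periodic Gibbs measure is a mixture of ergodic states. So an ergodic state exists. The symmetries of $\Z^3$ act transitively on the phases, so by~\eqref{eqn:phase} there is an ergodic state of each phase. By Propositions~\ref{prop:swap} and~\ref{prop:decay}, the state $\P_{3,1,0}$ of phase $(3,1,0)$ is unique and extremal. By symmetry, the same holds for every phase. This proves the last two sentences of the theorem.

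Translations by $2\ve_1$, $\ve_2$, and $\ve_3$ preserve the phase $(3,1,0)$, and hence preserve $\P_{3,1,0}$. This completes the first item.

Every site lies in exactly two conforming plates. They differ by the translation $\ve_2$, so they are equally likely, and they cannot both be present. The second item now follows from~\eqref{eqn:phase}. It shows in particular that $\P_{3,1,0}$ is not invariant under $\ve_1$.

The third item follows from Propositions~\ref{prop:swap} and~\ref{prop:decay}, a union bound over $u\in A$, and the choice of $w$ and $L$. \qed

\end{document}
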